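\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Corollary B}
\newtheorem*{thmc}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{question}{Question}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\Zp}{\bZ_{(p)}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\Ko}{\widetilde K_0(\bZ G)}
\newcommand{\bd}{\partial}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Qd}{Qd}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Smooth Actions of Odd Order Groups on Spheres}
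\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite group of odd order. We prove that, in the gap range and up to multiples, the Borel formula is the only restriction on the dimensions of the fixed sets of $p$-subgroups in a smooth $G$-action on a sphere. As a consequence, $G$ acts smoothly on a standard sphere with rank one isotropy if and only if it has rank at most two. For groups of even order there is a further obstruction, which finite $G$-CW-complexes do not detect.
\end{abstract}

\maketitle

\section{Introduction}

When a finite group $G$ acts smoothly on a sphere, the fixed set of each $p$-subgroup is a mod $p$ homology sphere, and the dimensions of these fixed sets obey the Borel-Smith conditions. For a $p$-group, every pattern of dimensions which arises in this way already occurs in a linear action \cite{DH}. For other groups there are many patterns which no representation provides, and one would like to know which of them come from smooth actions.

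Hambleton and Yal\c c\i n have pursued this problem in \cite{HY1}, \cite{HY2} and \cite{HY3}, guided by a test case. Write $\rk_p G$ for the largest $r$ with $(\bZ/p)^r\le G$, and $\rk G=\max_p\rk_pG$. An action has \emph{rank one isotropy} if all its isotropy subgroups have rank at most one.

\begin{question}
Which finite groups act smoothly on a sphere with rank one isotropy?
\end{question}

Such a group has rank at most two. The corresponding question for free actions is the spherical space form problem, solved by Madsen, Thomas and Wall \cite{MTW} after work of Milnor \cite{Mi1}, Swan and Petrie \cite{Pe}. For finite complexes the Question was answered in \cite[Theorem A]{HY3}: a rank two group $G$ acts with rank one isotropy on a finite $G$-CW-complex homotopy equivalent to a sphere if and only if it is $\Qd(p)$-free. This means that $\Qd(p)=(\bZ/p)^2\rtimes SL_2(p)$ does not embed in $N_G(K)/K$, for any odd prime $p$ and any $p'$-subgroup $K$. The recent survey \cite{HY4} presents these complexes as potential models for smooth actions. In this paper we construct the smooth actions for all groups of odd order.

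Let $\cP$ be the family of subgroups of $G$ of prime power order, including $1$. We consider conjugation-invariant functions $d\colon\cP\to\bZ_{\ge0}$ with $d(1)>0$, and think of $d(P)$ as $\dim M^P+1$, where $\dim\emptyset=-1$. Such a function satisfies the \emph{Borel formula} if
$$d(L)-d(K)=\sum_{i=0}^p\bigl(d(L_i)-d(K)\bigr)$$
whenever $L\lhd K\in\cP$ and $K/L\cong(\bZ/p)^2$, where the $L_i/L$ are the subgroups of order $p$ in $K/L$. It satisfies the \emph{gap condition} if
$$2d(Q)<d(P)\qquad\text{whenever $P<Q$ and $d(Q)>0$.}$$

\begin{thma}
Let $G$ be a finite group of odd order, and let $d\colon\cP\to\bZ_{\ge0}$ be a conjugation-invariant function with $d(1)>0$ which satisfies the gap condition. The following are equivalent.
\begin{enumerate}
\item The function $d$ satisfies the Borel formula.
\item For some $k\ge1$, there is a smooth $G$-action on a standard sphere $M$, with isotropy subgroups of prime power order, such that $\dim M^P=k\,d(P)-1$ for all $P\in\cP$.
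\end{enumerate}
\end{thma}

There is no restriction on the rank of $G$, and the tangent representations can also be prescribed (Theorem \ref{thm:main}). If $d$ vanishes on all non-trivial subgroups, we recover the odd order case of \cite{MTW}. The analogues for finite complexes are \cite[Theorem B]{HY3}, whose statement goes back to Petrie, and a theorem of Reeh and Yal\c c\i n \cite{RY}. For earlier constructions of smooth non-linear actions on spheres see \cite{DP2}, and for actions all of whose fixed sets are spheres see \cite{MR}.

\begin{thmb}
Every finite group $G$ of odd order acts smoothly on a standard sphere, with isotropy subgroups of prime power order, in such a way that $\rk_pG_x<\rk_pG$ for all points $x$ and all primes $p$ dividing $|G|$. In particular, $G$ acts smoothly on a sphere with rank one isotropy if and only if $\rk G\le2$, and the isotropy subgroups can then be taken cyclic of prime power order.
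\end{thmb}

Example \ref{ex:seven} gives a rank two group of odd order for which no such action is linear, and for which the fixed sets cannot all be spheres.

For groups of even order, the answer to the Question is not the one found for finite complexes. Let $U_p$ denote the group of upper unitriangular $3\times3$ matrices over $\bF_p$.

\begin{thmc}
Suppose that $G$ contains a subgroup $E\cong(\bZ/2)^2$ such that each involution in $E$ inverts the centre of some subgroup of $G$ isomorphic to $U_p$, with $p$ odd. Then $G$ has no continuous action on a sphere with rank one isotropy. There is a solvable, $\Qd(p)$-free group of rank two with this property.
\end{thmc}

This follows quickly from a known extension of Milnor's theorem. We do not classify the groups of even order which act, and we do not remove the gap condition from Theorem A.

The main difficulty in Theorem A is that the fixed set of a $p$-subgroup is only a $p$-local sphere. Bak's vanishing theorem \cite{Bak} for the odd-dimensional surgery groups of $\bZ G$ therefore does not apply on the singular strata. Moreover, the torsion created by $p$-local surgery contributes a finiteness obstruction on the free stratum. We handle both problems at once. The target of our surgery problem is a bundle of linear spheres, and a quadratic form gives it an open book decomposition. Passing to a cyclic cover branched along the binding multiplies the surgery obstructions by the degree of the cover. Covers of $2$-power degree kill these obstructions and put the finiteness obstruction into a removable form. They only change the target at the prime $2$, and the change can be undone by free surgery at the end.

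Several ingredients are borrowed. The use of a sphere bundle over an acyclic complex is from \cite{HY3}, the treatment of the projective class group follows Oliver and Petrie \cite{OP}, and surgery on one stratum at a time is the method of Dovermann and Petrie \cite{DP}. The branched covers are fibrewise Brieskorn manifolds. Brieskorn manifolds were used in a different way in \cite{Pe}.

Section \ref{sec:bundles} constructs the sphere bundles and studies their finiteness obstructions. Section \ref{sec:surgery} contains the surgery theory that we need. Theorem A is proved in Section \ref{sec:proof}, Corollary B in Section \ref{sec:small}, and Theorem C in Section \ref{sec:even}.

\section{Sphere bundles and finiteness obstructions}\label{sec:bundles}

Until Section \ref{sec:even}, the group $G$ has odd order. A \emph{$G$-complex} is a finite-dimensional $G$-CW-complex. For $P\in\cP$ we put $W_P=N_G(P)/P$. We put $R_P=\Zp$ if $P$ is a non-trivial $p$-group, and $R_P=\bZ$ if $P=1$.

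As in \cite{HY3}, a \emph{$G$-invariant family of Sylow representations} consists of complex representations $V_p$ of Sylow subgroups $G_p$, all of the same positive dimension, whose characters take equal values on $G$-conjugate elements. By conjugation and restriction, it determines a representation $V_P$ of each $P\in\cP$, up to isomorphism. We fix such a family and let
$$\cF=\{P\in\cP\mid (V_P)^P\ne0\}.$$
This family is closed under conjugation and taking subgroups.

\begin{definition}
A map $f\colon A\to Y$ of $G$-complexes with isotropy in $\cP$ is a \emph{singular equivalence} if $f^P$ is an $R_P$-homology equivalence for all $1\ne P\in\cP$.
\end{definition}

We write $C(f)$ for the mapping cone of the induced map of integral chain complexes. A chain complex is \emph{perfect} if it is quasi-isomorphic to a bounded complex of finitely generated projective modules.

\begin{lemma}\label{lem:perfect}
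Let $f\colon A\to Y$ be a map of $G$-complexes with isotropy in $\cP$.
\begin{enumerate}
\item If $f$ is a singular equivalence, and $H_*(A)$ and $H_*(Y)$ are finitely generated, then $C(f)$ is perfect over $\bZ G$.
\item Let $P\ne1$ be a $p$-subgroup, and suppose that $f^Q$ is a $\Zp$-homology equivalence for all $p$-subgroups $Q>P$. Suppose that $A$ is finite, that $H_*(Y^P;\Zp)$ is finitely generated, and that $Y^P$ has Euler characteristic zero and all Betti numbers at most one. Then $C(f^P)\otimes\Zp$ is quasi-isomorphic to a finite complex of free $\Zp W_P$-modules.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By the Mayer-Vietoris sequence, $f$ is a $\Zp$-homology equivalence on the sets where $G_p$ does not act freely. Hence $C(f)\otimes\Zp$ is quasi-isomorphic over $G_p$ to a bounded complex of free modules. It follows that a high syzygy in a resolution of $C(f)$ by finitely generated free $\bZ G$-modules is cohomologically trivial. It is also $\bZ$-free, so it is projective \cite[VI.8.10]{Br}.

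(2) The same argument shows that $C(f^P)\otimes\Zp$ is perfect. The character of its class in $K_0(\Zp W_P)$ vanishes on elements of order divisible by $p$, as for any projective module. At an element $g\ne1$ of order prime to $p$, its value is the difference of the Lefschetz numbers of $g$ on $Y^P$ and $A^P$. The first is zero, since an element of odd order acts trivially on a rational line. The second is zero, since $g$ has no fixed point in $A^P$. Thus the character is a multiple of the regular character. Projective $\Zp W_P$-modules are determined by their characters \cite{Sw}, so the class is that of a free module.
\end{proof}

In case (1) we let $w(f)$ be the class of $C(f)$ in the finite group $\Ko$. It is additive under composition, and it satisfies the inclusion-exclusion formula for unions. We denote the duality involution of $\Ko$ by $x\mapsto x^*$. The following subgroup is a variant of one introduced in \cite{OP}.

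\begin{definition}\label{def:B}
Let $\cB\le\Ko$ be the set of classes $[\widetilde C_*(A)]$, where $A$ is a finite based $G$-complex, all cells other than the base point have isotropy in $\cF$, and $A^P$ is $R_P$-acyclic for all $1\ne P\in\cP$.
\end{definition}

These chain complexes are perfect, by the proof of Lemma \ref{lem:perfect}. The set $\cB$ is closed under addition, by taking wedges, so it is a subgroup. For each element of $\cB$ we choose a representative $A$ which is a double suspension. We fix an integer $c\ge2$ larger than the dimensions of these finitely many complexes.

\begin{proposition}\label{prop:bundle}
There is a contractible $G$-complex $B$ with isotropy in $\cP$, such that $B^P$ is $c$-connected and $R_P$-acyclic for all $P\in\cP$. There is a complex $G$-vector bundle $\zeta_0$ over $B$, and an integer $k_0\ge2$, such that the fibre over each $b\in B$ is isomorphic to $V_{G_b}^{\oplus k_0}$.
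\end{proposition}

\begin{proof}
A complex with all the stated properties except $c$-connectivity is given by \cite[Theorem 2.1]{HY3}. Let $B$ be the join of $c+2$ copies of it. By \cite[Theorem 2.7]{LO}, some multiple of any compatible family of representations of the isotropy subgroups of a finite-dimensional $G$-complex is the family of fibres of a $G$-vector bundle.
\end{proof}

Let $\zeta$ be a positive multiple of $\zeta_0$, and let $n(P)$ be the real rank of the bundle $\zeta^P$ over $B^P$. The sphere bundle $S(\zeta)$ has isotropy in $\cF$. For $P\in\cF$, the number $n(P)$ is even and at least $4$. The space $S(\zeta)^P$ is simply connected and has the $R_P$-homology of its fibre $S^{n(P)-1}$.

\begin{lemma}\label{lem:extend}
Every $G$-map from a finite $G$-complex $A$ to $S(\zeta)$ extends to a singular equivalence $A'\to S(\zeta)$, where $A'\supseteq A$ is finite.
\end{lemma}

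\begin{proof}
We treat the conjugacy classes of non-trivial $P\in\cF$ in decreasing order. Cells of type $G/P$ only change the fixed sets of subgroups conjugate into $P$. First attach such cells to make $A^P$ simply connected. Next use the relative Hurewicz theorem over $R_P$ to kill the $R_P$-homology of the mapping cone, starting in the lowest degree. By Lemma \ref{lem:perfect}(2), after finitely many steps this homology is a stably free $R_PW_P$-module in a single degree. Trivially attached cells make it free, and cells attached along a basis kill it.
\end{proof}

\begin{proposition}\label{prop:inB}
Let $\zeta=k\zeta_0$, where $k$ is divisible by the order of $\Ko$. Then $w(f)\in\cB$ for every singular equivalence $f\colon A\to S(\zeta)$ with $A$ finite.
\end{proposition}

\begin{proof}
First let $\zeta$ be any positive multiple of $\zeta_0$. Singular equivalences from finite complexes to $S(\zeta)$ exist by Lemma \ref{lem:extend}. Given two of them, extend their disjoint union to a third, $f''\colon A''\to S(\zeta)$. Then $w(f)-w(f'')=[\widetilde C_*(A''/A)]\in\cB$. So the class $w(\zeta)$ of $w(f)$ in $\Ko/\cB$ does not depend on $f$. It is enough to prove that $w(\zeta\oplus\zeta')=w(\zeta)+w(\zeta')$.

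The space $S(\zeta\oplus\zeta')$ is obtained from $S(\zeta')$ by attaching $S(\zeta)\times_BD(\zeta')$ along the projection of $S(\zeta)\times_BS(\zeta')$. Choose a singular equivalence $f\colon A\to S(\zeta)$ with $A$ finite. Extend the projection $A\times_BS(\zeta')\to S(\zeta')$ to a singular equivalence $f'\colon A'\to S(\zeta')$ with $A'$ finite. We obtain a map
$$f''\colon A'\cup\bigl(A\times_BD(\zeta')\bigr)\to S(\zeta\oplus\zeta').$$
Modulo $A'$ and $S(\zeta')$, this is the map of Thom spaces induced by $f$. The Thom isomorphism shows that $f''$ is a singular equivalence. Since $\zeta'$ is a complex bundle, it also shows that $w(f'')=w(f')+w(f)$.
\end{proof}

\section{Surgery on a single stratum}\label{sec:surgery}

Let $\xi$ be a positive multiple of $\zeta_0$, and let $(Y,\bd Y)$ be a pair of $G$-complexes over $B$. We use the same letter for the pullbacks of $\xi$. A \emph{normal map} is a $G$-map $f\colon(N,\bd N)\to(Y,\bd Y)$ from a compact smooth $G$-manifold, together with an isomorphism
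$$TN\oplus\bR^a\cong\xi\oplus\bR^b,$$
where $G$ acts trivially on $\bR^a$ and $\bR^b$. This isomorphism orients each $N^P$, and $W_P$ preserves the orientation. It also identifies the normal bundle of $N^P$ with the complement of $\xi^P$ in $\xi$.

Suppose that a sphere is embedded in the part of $N$ with isotropy exactly $P$, disjointly from its $W_P$-translates, and that a null-homotopy of it in $Y^P$ is given. The null-homotopy trivializes $\xi$ over the sphere, as a $P$-vector bundle. So a framed surgery on the orbit of this sphere in $N^P$ extends to a $G$-surgery on the normal map. We call this a surgery \emph{of type $P$}. It changes $N^Q$ only if $Q$ is conjugate into $P$.

The next statement is standard when $Y$ is a $G$-manifold \cite{DP}. Our targets are infinite complexes, so we include the reduction to free actions.

\begin{proposition}\label{prop:surgery}
Let $f\colon(N,\bd N)\to(Y,\bd Y)$ be a normal map and let $P\in\cF$. Put $R=R_P$, $W=W_P$ and $e=\dim N^P$. Suppose that $e\ge2c+10$ and that
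\begin{enumerate}
\item[(a)] $Y^P$ is simply connected, and $(Y^P,\bd Y^P)$ satisfies Poincar\'e duality over $R$ with fundamental class $f_*[N^P]$;
\item[(b)] $\dim N^Q\le e/2-4$ for all $Q>P$;
\item[(c)] $C(f^P)\otimes R$ and $C(\bd f^P)\otimes R$ are quasi-isomorphic to finite complexes of free $RW$-modules.
\end{enumerate}
Then the following hold.
\begin{enumerate}
\item If $\bd Y^P$ is non-empty and simply connected, then surgeries of type $P$ on $\bd N$ and on the interior of $N$ make $f^P$ and $\bd f^P$ into $R$-homology equivalences.
\item If $e$ is odd and $\bd f^P$ is an $R$-homology equivalence, then there is an obstruction $\sigma_P(f)\in L_e^h(RW)$. If it vanishes, interior surgeries of type $P$ make $N^P$ simply connected and $f^P$ an $R$-homology equivalence. The obstruction is additive under gluing along a part of the boundary on which the maps are $R$-homology equivalences of pairs.
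\end{enumerate}
If the fixed sets of the subgroups in $\cF$ on $N$, $\bd N$, $Y$ and $\bd Y$ are $c$-connected, then the surgeries can be chosen to preserve this property.
\end{proposition}

\begin{proof}
By (b), spheres of dimension at most $e/2+2$ can be moved off the singular set of the $W$-action on $N^P$. Do surgery below the middle dimension, also on the boundary in case (1). Then $N^P$ is simply connected, and so is $\bd N^P$ in case (1). By (a) and (c), the mapping cones over $R$ are now equivalent to finite free complexes in degrees within $2$ of $e/2$.

As in Lemma \ref{lem:extend}, we can therefore attach finitely many free $W$-cells of dimension at most $e/2+2$ to $(N^P,\bd N^P)$ to obtain a pair $(Y',\bd Y')$ with an $R$-homology equivalence to $(Y^P,\bd Y^P)$. In case (2) no cells are attached to the boundary.

Write $N^P=N_0\cup N_1$, where $N_1$ is an invariant regular neighbourhood of the singular set. By (b), the cells can be attached away from $N_1$. So $Y'=Y_0\cup N_1$, where $Y_0$ is a finite, simply connected, free $W$-complex containing $N_0$. Both $Y'$ and $N_1$ satisfy duality over $R$, with fundamental classes coming from $[N^P]$. By the five lemma, so does $Y_0$, relative to its boundary.

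Thus $N_0/W\to Y_0/W$ is an ordinary degree one normal map to a finite Poincar\'e complex over $RW$. It is the identity on the frontier of $N_1/W$, and it has the same surgery kernel as $f^P$. Statements (1) and (2) are the $\pi$-$\pi$ theorem and the odd-dimensional surgery theorem for this map, relative to the frontier. See \cite[Chapters 3, 4 and 6]{Wa} for $R=\bZ$, and \cite[Chapter I]{CS} or \cite{Pa} for $R=\Zp$. The complexes $Y_0$ glue when the normal maps do, so additivity is the usual additivity of surgery obstructions.

In the $c$-connected case, only spheres of dimensions between $c+1$ and $e/2+1$ are needed. Surgeries on these spheres preserve the $c$-connectivity of every fixed set.
\end{proof}

\begin{lemma}\label{lem:torsion}
If $p$ and $e$ are odd and $W$ is finite, then every element of $L^h_e(\Zp W)$ has $2$-power order.
\end{lemma}

\begin{proof}
We use the localization sequence for $\Zp W\to\bQ W$ \cite[Chapter 3]{Ra}. The projective $L$-group $L^p_e(\bQ W)$ is zero, since $\bQ W$ is semisimple. So $L^h_e(\bQ W)$ is killed by $2$, by the Rothenberg sequence. The relative term of the localization sequence is unchanged by $p$-adic completion. It is therefore a module over the Witt ring of $\widehat\bZ_p$, in which $4=0$.
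\end{proof}

The last result of this section lets us vary the finiteness obstruction.

\begin{lemma}\label{lem:vary}
Let $f\colon M\to S(\xi)$ be a normal map and a singular equivalence, where $M$ is closed and odd-dimensional. Suppose that $M^P$ and $S(\xi)^P$ are $c$-connected for all $P\in\cF$, that $\dim M^P\ge2c+10$, and that $\dim M^Q\le\frac12\dim M^P-4$ for $Q>P$. For every $b\in\cB$, the map $f$ is normally cobordant to a singular equivalence $f'$ with
$$w(f')=w(f)-b+b^*.$$
\end{lemma}

\begin{proof}
Let $A$ be the chosen representative of $b$. Its cells other than the base point have dimensions between $2$ and $c$. We build a normal cobordism $Z$ on $M\times I$, with one equivariant handle for each equivariant cell of $A$, so that $Z/M\simeq_GA$.

Suppose that $Z_j/M\simeq_GA_j$, and that the next cell is $G/P\times D^i$. The spaces $Z_j^P$ and $A_j^P$ are simply connected and $M^P$ is $c$-connected, so the collapse $Z_j^P\to A_j^P$ is $c$-connected. Hence the attaching map lifts to $Z_j^P$. By general position we may take the lift to be an embedded sphere in the upper boundary of $Z_j$, with isotropy exactly $P$ and disjoint translates. It is null-homotopic in $S(\xi)^P$, and the trace of the resulting surgery is $Z_{j+1}$.

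Let $M'$ be the upper boundary of $Z$. The inclusion $M\to Z$ is a singular equivalence. By Lefschetz duality on the fixed sets, so is $M'\to Z$. Since $Z$ has even dimension, duality also gives
$$[C_*(Z,M')]=[C_*(Z,M)]^*=b^*.$$
If $g\colon Z\to S(\xi)$ is the map on the cobordism, then $w(f)=b+w(g)$ and $w(f')=b^*+w(g)$.
\end{proof}

\section{The Proof of Theorem A}\label{sec:proof}

We prove the following more precise result.

\begin{theorem}\label{thm:main}
Let $G$ have odd order, and let $\{V_p\}$ be a $G$-invariant family of Sylow representations such that $P\mapsto\dim(V_P)^P$ satisfies the gap condition. Then there is an integer $\ell\ge1$ and a smooth $G$-action on a standard sphere $M$, whose isotropy subgroups are exactly the members of $\cF$, such that
$$T_xM\oplus\bR\cong V_{G_x}^{\oplus\ell}$$
as real representations of $G_x$, for every $x\in M$.
\end{theorem}

Take $\zeta=k\zeta_0$, with $k$ divisible by the order of $\Ko$. By the gap condition, we can choose $k$ so large that
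$$n(P)\ge c+10\qquad\text{and}\qquad n(P)-2n(Q)\ge10$$
for all $P\in\cF$ and all $Q\in\cF$ with $Q>P$. These inequalities give all the dimension hypotheses of Section \ref{sec:surgery} for the manifolds below. Put $n=n(1)$. We regard $\zeta$ as a real bundle with an invariant Euclidean metric, and set $\xi=\zeta\otimes_\bR\bC\cong\zeta\oplus\zeta$.

\subsection{Branched covers of the target}

Define an invariant function $q\colon\xi\to\bC$ by
$$q(x+iy)=|x|^2-|y|^2+2i\langle x,y\rangle.$$
For $m\ge1$, let
$$X_m=\{(v,t)\in S(\xi)\times\bC\mid t^m=q(v)\}.$$
Thus $X_1=S(\xi)$. The fibre of $X_m\to B$ is the Brieskorn manifold $\Sigma(2,\dots,2,m)$ of dimension $2n-1$. Since $n$ is even, it is $(n-2)$-connected, and its only non-zero homology group in degrees strictly between $0$ and $2n-1$ is $H_{n-1}\cong\bZ/m$ (see \cite[\S\S8--9]{Mi2}).

The \emph{page} $\Phi\subset X_m$ is the subspace where $t\in[0,\infty)$, and the \emph{binding} $\bd\Phi$ is the subspace where $t=0$. They do not depend on $m$, since
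$$\Phi=\{x+iy\in S(\xi)\mid x\perp y,\ |x|\ge|y|\}.$$
The map $x+iy\mapsto x/|x|$ makes $\Phi$ a disc bundle over $S(\zeta)$. The fibre of $\bd\Phi\to B$ is the Stiefel manifold $V_2(\bR^n)$, which has the homology of $S^{n-2}\times S^{n-1}$.

Let $\Theta_m$ be the result of cutting $X_m$ open along $\Phi$. The flow $(v,t)\mapsto(e^{im\theta/2}v,e^{i\theta}t)$ identifies $\Theta_m$ with $\Phi\times[0,2\pi]$, with each interval over $\bd\Phi$ collapsed to a point. Its boundary consists of two copies of $\Phi$, and the inclusion of either copy is a $G$-homotopy equivalence.

For $P\in\cF$, the $P$-fixed sets of all these spaces are obtained by the same constructions from $\zeta^P\to B^P$. They are therefore $c$-connected, and they have the $R_P$-homology of their fibres, which are compact oriented manifolds. In particular they satisfy Poincar\'e duality over $R_P$. Degrees will be measured with respect to the fundamental classes of the fibres. The spaces $\Phi$, $\bd\Phi$ and $\Theta_m$ satisfy the hypotheses on $Y$ in Lemma \ref{lem:perfect}(2).

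Since $B$ is contractible, $\xi$ is trivial as a non-equivariant bundle. Fixing a trivialization, we obtain a stable framing of the source of any normal map.

\begin{definition}
A normal map $f\colon M\to X_m$, with $M$ closed of dimension $2n-1$, is \emph{admissible} if
\begin{enumerate}
\item $f$ has degree one, and the degree of $f^P$ is a unit in $R_P$ for all $P\in\cF$;
\item $t\circ f\colon M\to\bC$ is smooth, and transverse to $0$ and to the ray $(0,\infty)$;
\item the underlying framed manifold $M$ is a framed boundary.
\end{enumerate}
We then put $F=f^{-1}(\Phi)$, and let $T$ be the result of cutting $M$ open along $F$.
\end{definition}

Smoothness of $t\circ f$ is harmless. A map to $X_m$ consists of a map to $B$ and a section of the induced bundle of manifolds, and the section can be smoothed.

An admissible map restricts to normal maps $(F,\bd F)\to(\Phi,\bd\Phi)$ and $T\to\Theta_m$, with the same degrees as $f$. The boundary of $T$ is the union of two copies $F_0$ and $F_1$ of $F$. The equivariant normal bundles of $\bd F$ and $F$ in $M$ are trivial. So a surgery on $\bd F$, or on the interior of $F$, extends to a surgery on $M$ by taking the product of the handle with $D^2$ or $D^1$. These surgeries, and those in the interior of $T$, preserve admissibility.

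For $r\ge1$, the \emph{$r$-fold branched cover} of an admissible map $f$ is
$$M_r=\{(y,s)\in M\times\bC\mid s^r=t(f(y))\}\longrightarrow X_{mr},$$
where $(y,s)$ is sent to $(v,s)$ if $f(y)=(v,t)$. The manifold $M_r$ is a regular level set of an invariant function on $M\times\bC$. So $TM_r\oplus\bC$ is the pullback of $TM\oplus\bC$, and we again have a normal map.

This map is admissible. The degrees are unchanged, and (2) is clear. For (3), extend $t\circ f$ over a framed coboundary of $M$, with $0$ as a regular value, and form the same branched cover.

The preimage of the page in $M_r$ is a copy of $F$, mapping to $\Phi$ as before. Cutting along it gives
$$T_r=T\cup_FT\cup_F\dots\cup_FT\longrightarrow\Theta_{mr}=\Theta_m\cup_\Phi\dots\cup_\Phi\Theta_m,$$
with $r$ pieces, one for each sector $2\pi j/r\le\arg s\le2\pi(j+1)/r$. On each piece we have a copy of the normal map $T\to\Theta_m$.

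\subsection{Surgery on the page}

\begin{lemma}\label{lem:page}
There is an admissible map to $X_1$ for which $F\to\Phi$ and $\bd F\to\bd\Phi$ are singular equivalences, and $F^P$, $\bd F^P$ and $T^P$ are $c$-connected for all $P\in\cF$.
\end{lemma}

\begin{proof}
Choose integers $a_p$ with $\sum_pa_p[G:G_p]=1$, and choose points $b_p\in B^{G_p}$. Let
$$M=\coprod_pa_p\cdot\bigl(G\times_{G_p}S(\xi_{b_p})\bigr),$$
mapped to $S(\xi)$ by the inclusions of fibres. We use the bundle isomorphisms $TS(\xi_{b_p})\oplus\bR\cong\xi$. A negative coefficient means $|a_p|$ copies, with the $\bR$-coordinate reversed.

This map has degree one. For a non-trivial $p$-group $P\in\cF$, the degree on the $P$-fixed set is
$$a_p\,|(G/G_p)^P|\equiv a_p[G:G_p]\equiv1\pmod p.$$
Conditions (2) and (3) hold on each linear sphere, so the map is admissible.

Working through the conjugacy classes in $\cF$ in decreasing order, make the fixed sets of $\bd F$, and then those of $F$, $c$-connected by low-dimensional surgeries. This is possible because the fixed sets of the targets are $c$-connected.

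Now go through the non-trivial $P\in\cF$ in decreasing order and apply Proposition \ref{prop:surgery}(1) to $(F,\bd F)\to(\Phi,\bd\Phi)$. At each step, hypothesis (c) follows from Lemma \ref{lem:perfect}(2) and the previous steps. Finally, make the fixed sets of $T$ $c$-connected by surgeries in its interior.
\end{proof}

\subsection{The inductive step}

From now on $F$ is not changed. The connectivity statements in Lemma \ref{lem:page} persist under branched covers, by the description of $T_r$.

\begin{lemma}\label{lem:strata}
For some power $m$ of $2$, there is an admissible map to $X_m$ which has the properties in Lemma \ref{lem:page}, and for which $T\to\Theta_m$ is also a singular equivalence.
\end{lemma}

\begin{proof}
We again treat the conjugacy classes of non-trivial $P\in\cF$ in decreasing order. Suppose that $T^Q\to\Theta_m^Q$ is an $R_Q$-homology equivalence for all the subgroups $Q$ treated before $P$. By the Mayer-Vietoris sequence, this remains true after passing to any branched cover.

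The map $\bd T\to\bd\Theta_m$ is a singular equivalence, by Lemma \ref{lem:page}. So Lemma \ref{lem:perfect}(2) and Proposition \ref{prop:surgery}(2) give an obstruction
$$\sigma_P(T)\in L^h_{2n(P)-1}(R_PW_P).$$
By Lemma \ref{lem:torsion}, its order $r$ is a power of $2$. The pieces of $T_r$ are glued along $(F,\bd F)$, where the map is a singular equivalence of pairs. Hence
$$\sigma_P(T_r)=r\,\sigma_P(T)=0.$$
Replace $M$ by $M_r$, and do surgeries of type $P$ in the interior of $T_r$. These make $T_r^P\to\Theta_{mr}^P$ an $R_P$-homology equivalence, and do not change the fixed sets already treated.
\end{proof}

The manifold $M$ is the union of $T$ and a copy of $F\times I$ along $\bd T$. So the map $M\to X_m$ of Lemma \ref{lem:strata} is a singular equivalence, and each $M^P$ with $P\in\cF$ is $c$-connected. The same holds for all its branched covers.

\subsection{The finiteness obstruction}

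\begin{lemma}\label{lem:finite}
There is a normal map $f\colon M\to S(\xi)$, with $M$ closed of dimension $2n-1$, such that $f$ is a singular equivalence, $\deg f\equiv1\pmod{|G|}$, $w(f)=0$, and $M$ is a framed boundary.
\end{lemma}

\begin{proof}
Start with the map of Lemma \ref{lem:strata}. For a piece $N$ of $M$, write $w(N)$ for the obstruction of the map from $N$ to the corresponding piece of $X_m$. We have
$$w(M)=w(T)+w(F)-w(\bd T),\qquad w(\bd T)=2w(F)-w(\bd F).$$
Hence $w(M)=u+w(\bd F)$, where $u=w(T)-w(F)$.

Since $C_*(\Theta_m,\Phi)$ is acyclic, we have $u=-[C_*(T,F_i)]$ for both $i=0$ and $i=1$. The complex $T/F_0$ satisfies the conditions of Definition \ref{def:B}, so $u\in\cB$. Since $T$ has odd dimension, duality between $(T,F_0)$ and $(T,F_1)$ gives $u^*=-u$.

The map $(F,\bd F)\to(\Phi,\bd\Phi)$ has degree one, so its absolute and relative surgery kernels are dual complexes over $\bZ G$. Since $F$ has even dimension, the exact sequence of the pair gives
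$$w(\bd F)=w(F)-w(F)^*.$$
Also $\Phi\simeq_GS(\zeta)$, so $w(F)\in\cB$ by Proposition \ref{prop:inB}.

Choose a power $r\ge2$ of $2$ such that $mr\equiv1\pmod{|G|}$. Passing to the $r$-fold branched cover replaces $u$ by $ru$ and leaves $F$ unchanged. Therefore
$$w(M_r)=ru+w(F)-w(F)^*=b-b^*,\qquad\text{where }b=\tfrac r2\,u+w(F)\in\cB.$$

Now consider the projection $\pi\colon X_{mr}\to S(\xi)$. It has degree $mr$ on every non-empty fixed set. Since $mr$ is a power of $2$ and $|G|$ is odd, $\pi$ is a singular equivalence. The homology of $C(\pi)$ consists of two copies of $\bZ/mr$, in degrees $n$ and $2n-1$. The group $G$ acts trivially on both, because the automorphism group of $\bZ/mr$ is a $2$-group. These modules have order prime to $|G|$, so they are perfect. Their degrees have opposite parity, so $w(\pi)=0$.

The composite $M_r\to S(\xi)$ is thus a normal map of degree $mr$, and a singular equivalence with obstruction $b-b^*$. Lemma \ref{lem:vary} completes the proof.
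\end{proof}

\subsection{Surgery on the free stratum}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take the map $f$ of Lemma \ref{lem:finite}. Add copies of $\pm G\times S^{2n-1}$, each mapped to the orbit of a fibre, to make the degree equal to one. This changes neither the singular set, nor $w(f)$, nor the framed bordism class.

Since $w(f)=0$, Proposition \ref{prop:surgery}(2) applies with $P=1$. The obstruction lies in $L^h_{2n-1}(\bZ G)$, and this group is zero because $G$ has odd order \cite{Bak}. After free surgery, $M$ is a homotopy sphere with a smooth $G$-action.

It remains to make the smooth structure standard. The sphere $M$ bounds a framed manifold $Z$ of dimension $2n\equiv0\pmod4$. The signature of $Z$ is divisible by $8$, and $M$ is the standard sphere if this signature is zero \cite{KM}.

Consider the homomorphism $L_0^h(\bZ G)\to8\bZ$ which takes the signature of the underlying integral form. Its image contains $8|G|$, the signature of $E_8\otimes\bZ G$. The multisignature homomorphism from $L_0^h(\bZ G)$ to the group of real-valued virtual characters is onto after inverting $2$ (see \cite[Chapter 13A]{Wa}, \cite{Wa2}). Applying this to the trivial character shows that the image also contains a power of $2$. Since $|G|$ is odd, the image is all of $8\bZ$.

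Choose an element of $L_0^h(\bZ G)$ whose underlying signature is the negative of the signature of $Z$. Apply Wall's realization theorem \cite[Theorem 5.8]{Wa} to this element, on the orbit space of the complement of a regular neighbourhood of the singular set, relative to the boundary. We obtain a normal $G$-cobordism from $M$ to another homotopy sphere with the same singular set. The new sphere bounds a framed manifold of signature zero, so it is standard.

Since $M$ maps to $S(\xi)$, its isotropy subgroups lie in $\cF$. For $P\in\cF$, the set $M^P$ is non-empty of dimension $2n(P)-1$, so $P$ is an isotropy subgroup by the gap condition. The bundle isomorphism of the normal map gives the tangent representations, with $\ell=2kk_0$.
\end{proof}

\begin{proof}[Proof of Theorem A]
The implication (2)$\Rightarrow$(1) is Borel's theorem \cite[Chapter XIII]{Bo}.

Assume (1). The gap condition makes $d$ monotone, and $2d$ satisfies all the Borel-Smith conditions, since the remaining condition at an odd prime concerns parity. A monotone non-negative Borel-Smith function on a $p$-group is the dimension function of a real representation (\cite{DH}, \cite[III.5]{tD}). So $G_p$ has a real representation whose $P$-fixed subspace has dimension $2d(P)$ for all $P\le G_p$.

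Complexify it, and let $V_p$ be the sum of its conjugates under the Galois group of the field of $|G|$-th roots of unity. Then $\dim_\bC V_p^P=2\varphi(|G|)\,d(P)$, where $\varphi$ is Euler's function, and $V_p$ has a rational-valued character. The value of such a character at $g$ is determined by the dimensions of the fixed subspaces of the subgroups of $\langle g\rangle$. Since $d$ is conjugation-invariant, $\{V_p\}$ is a $G$-invariant family. Theorem \ref{thm:main} now gives (2).
\end{proof}

\section{Actions with small isotropy}\label{sec:small}

\begin{proof}[Proof of Corollary B]
Fix a prime $p$ dividing $|G|$, and identify $G_p$ with its image in $\overline G=G/O_{p'}(G)$. Let $A$ be the normal closure in $\overline G$ of $\Omega_1Z(G_p)$. The group $\overline G$ is solvable, by the Feit-Thompson theorem, and $A$ is a non-trivial elementary abelian normal $p$-subgroup.

We use Glauberman's theorem on Thompson factorization \cite[\S\S9.2--9.3]{KS}: in a solvable group with $O_{p'}=1$ which does not involve $SL_2(p)$, this subgroup $A$ is centralized by every elementary abelian $p$-subgroup of maximal rank. The theorem applies because $|G|$ is odd. By maximality, every such subgroup contains $A$.

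Let $V_p=\Ind_A^{G_p}(\bC[A]/\bC)$. Its character has the value $-[G_p:A]$ on $A\smallsetminus\{1\}$ and vanishes outside $A$. An element of $G_p$ which is $G$-conjugate to an element of $A$ lies in $A$, because $A$ is normal in $\overline G$. So the character takes equal values on $G$-conjugate elements. For $P\le G_p$ we have
$$\dim V_p^P=[G_p:A]\,\frac{|A|-|A\cap P|}{|P|}.$$
This vanishes when $A\le P$, and in particular when $\rk_pP=\rk_pG$. If $P<Q\le G_p$, then $\dim V_p^Q\le\frac13\dim V_p^P$, so the gap condition holds.

Replace the $V_p$ by multiples of a common dimension, and apply Theorem \ref{thm:main}. This proves the first statement. If $\rk G\le2$, the isotropy subgroups are $p$-groups of odd order and rank at most one, so they are cyclic. Conversely, a group $(\bZ/p)^3$ cannot act on a sphere with rank one isotropy: the Borel formula gives $d=0$ first on its subgroups of order $p$, and then on the trivial subgroup.
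\end{proof}

The following observation is used twice below. It is also part of the argument for $\Qd(p)$ in \cite[Section 5]{HY1}.

\begin{lemma}\label{lem:centre}
If $p$ is odd and $U_p$ acts on a sphere with rank one isotropy, then its centre $Z$ acts freely.
\end{lemma}

\begin{proof}
Every subgroup properly containing $Z$ has rank two, and so has no fixed points. The Borel formula for $U_p/Z$ gives $d(Z)=0$.
\end{proof}

\begin{example}\label{ex:seven}
Let $G=U_7\rtimes D$, where $D\cong(\bZ/3)^2$ consists of the matrices $\diag(a,1,b)$ over $\bF_7$ with $a^3=b^3=1$. This group has odd order and rank two. By Corollary B, it acts smoothly on a standard sphere $M$ with cyclic isotropy of prime power order.

No linear action of $G$ has rank one isotropy. Otherwise, some irreducible complex representation $V$ would have this property, and the centre $Z$ of $U_7$ would have no fixed vector in $V$. By Clifford theory, $V$ is induced from a representation $V'$ of $U_7\rtimes D_0$, where $D_0=C_D(Z)$ has order $3$ and $V'$ is irreducible of dimension $7$ on $U_7$. Let $H$ be generated by the elementary matrix $e_{12}$. The group $D_0$ permutes the seven eigenlines of $H\times Z$ in $V'$, with two free orbits. Hence $V^D\cong(V')^{D_0}\ne0$, a contradiction.

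The fixed sets of $M$ cannot all be spheres. The seven complements to $Z$ in $H\times Z$ are conjugate, so the Borel formula gives $d(1)=7d(H)$ and $M^H\ne\emptyset$. The group $D$ normalizes $H$, and acts freely on $M^H$ because the isotropy subgroups have prime power order. Thus $M^H$ is not a mod $3$ homology sphere. This is the restriction on normalizers in \cite[Theorem A(ii)]{HY2}. It shows that the action on $M$ cannot be obtained by smoothing a homotopy representation.
\end{example}

\section{Groups of even order}\label{sec:even}

In this section actions are only assumed to be continuous, and cohomology is \v Cech cohomology. For a $p$-group $P$ acting on $S=S^N$, the set $S^P$ has the mod $p$ cohomology of a sphere, whose dimension we denote by $d(P)-1$. The Borel formula, and hence Lemma \ref{lem:centre}, holds in this generality \cite[Chapter XIII]{Bo}.

The next lemma extends Milnor's theorem \cite{Mi1}. Results of this kind are known (see Montgomery and Yang \cite{MY}, and compare \cite{Do}), and we include a proof for convenience.

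\begin{lemma}\label{lem:milnor}
Let $z$ and $z'$ be homeomorphisms of $S$ with $z^2=(z')^2=1$, such that $z(x)\ne z'(x)$ for all $x$. Then $d(\langle z\rangle)+d(\langle z'\rangle)=d(1)$.
\end{lemma}

\begin{proof}
Let $Y=\{(x,y)\in S\times S\mid y\ne z'(x)\}$, and let $\Gamma\subset Y$ be the graph of $z$. The first projection makes $Y$ an $\bR^N$-bundle over $S$, and $\Gamma$ is a section. So $H^*(Y,\Gamma;\bF_2)=0$.

Both spaces are invariant under the interchange of factors, and their fixed sets are $S\smallsetminus S^{z'}$ and $S^z$. By Smith theory for pairs \cite[III.7]{Bre}, these two sets have the same mod $2$ cohomology. By Alexander duality, the first has the cohomology of a sphere of dimension $N-d(\langle z'\rangle)$. Hence $d(\langle z\rangle)-1=N-d(\langle z'\rangle)$.
\end{proof}

\begin{proof}[Proof of Theorem C]
Suppose that $G$ acts on $S$ with rank one isotropy. Let $z\in E$ be an involution, and let $g$ generate the centre of a subgroup isomorphic to $U_p$ which is inverted by $z$ as in the hypothesis. By Lemma \ref{lem:centre}, $\langle g\rangle$ acts freely. So Lemma \ref{lem:milnor} applies to $z$ and its conjugate $gzg^{-1}=g^2z$, and gives $d(\langle z\rangle)=d(1)/2$.

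Since $d(E)=0$, the Borel formula for $E$ now reads $d(1)=3d(1)/2$. This is impossible.

For the last statement, let $z_p=\diag(-1,1,1)$, which normalizes $U_p$ and inverts its centre. Put
$$G=(U_3\rtimes\langle z_3\rangle)\times(U_5\rtimes\langle z_5\rangle),\qquad E=\langle z_3,z_5\rangle.$$
Each involution in $E$ inverts the centre of $U_3$ or of $U_5$. The group $G$ is solvable of rank two. It is $\Qd(p)$-free, because its order is not divisible by $8$.
\end{proof}

By \cite[Theorem A]{HY3}, this last group acts with rank one isotropy on a finite complex homotopy equivalent to a sphere. By Corollary B, its normal subgroup of index four acts smoothly on a sphere with rank one isotropy. The hypothesis of odd order in Corollary B therefore cannot be replaced by solvability.

\end{document}
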